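\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage[margin=1.10in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Optimal regularity for Pucci's equation in the plane}
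\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the optimal interior regularity for Pucci's extremal equation in the plane. For ellipticity ratio $K>1$, solutions satisfy a uniform estimate of an explicit order $s(K)>3$, and this order is attained. In high dimensions the opposite happens: for each $K>1$, the Evans--Krylov exponent of the equation is exponentially small in the dimension, so solutions need not be $C^{2,1}$. The planar theorem yields a sharp Liouville theorem and Schauder estimates with every H\"older exponent below one.
\end{abstract}

\maketitle

\section{Introduction and main theorem}

This paper concerns the regularity, beyond the Evans--Krylov theorem, of viscosity solutions of Pucci's equation \cite{Pucci}
\begin{equation}\label{eq:pucci}
	\M(D^2u)\coloneqq\sum_{i=1}^n\mu\bigl(\lambda_i(D^2u)\bigr)=0,\qquad \mu(t)\coloneqq\max\{Kt,t\},\qquad K>1.
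\end{equation}
Here $\lambda_i$ denotes the eigenvalues. Up to a constant factor, $\M$ is the maximal operator with ellipticity ratio $K$. The minimal operator is covered by changing the sign of $u$.

Since $\M$ is convex, solutions are $C^{2,\gamma_0}$ for a small $\gamma_0=\gamma_0(n,K)>0$, by the theorem of Evans \cite{Evans} and Krylov \cite{Krylov}. Schauder theory gives nothing more at points where $D^2u$ has a zero eigenvalue, because $\M$ is not differentiable there. The optimal regularity, and in particular the validity of $C^{2,1}$ estimates, has remained open; see the discussion of open problems in \cite[Chapter~4]{FRRO}. In the plane, explicit values of $\gamma_0$ follow from the linear estimates of Nirenberg \cite{Nirenberg} and of Baernstein and Kovalev \cite{BK}, applied to the first derivatives of $u$. These values are less than one and tend to zero as $K\to\infty$.

Two results on related equations point in opposite directions. Caffarelli, De Silva, and Savin \cite{CDS} proved $C^{2,1}$ regularity for the planar Bellman equation with two constant-coefficient operators. Caffarelli and Stefanelli \cite{CS} gave a self-similar counterexample to $C^{2,1}$ regularity in the parabolic setting. We show that both kinds of behavior occur for \eqref{eq:pucci}, depending on the dimension.

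\subsection{Main result}

Define
\begin{equation}\label{eq:order}
	s(K)\coloneqq2+\frac{K+1}{16K}\Bigl(K+1+\sqrt{K^2+34K+1}\Bigr),
\end{equation}
and write $s(K)=m+\gamma$, with $m$ an integer and $0<\gamma\le1$.

\begin{theorem}\label{thm:main}
Let $K>1$. There is $C=C(K)$ such that every bounded viscosity solution of \eqref{eq:pucci} in $B_1\subset\R^2$ satisfies
\begin{equation}\label{eq:main}
	\sum_{i=0}^m\norm{D^iu}_{L^\infty(B_{1/2})}+[D^mu]_{C^{0,\gamma}(B_{1/2})}\le C\norm u_{L^\infty(B_1)}.
\end{equation}
The order is optimal: there is a solution in $\R^2$, homogeneous of degree $s(K)$, which near the origin belongs neither to $C^{m+1}$ nor to $C^{m,\gamma'}$ for any $\gamma'\in(\gamma,1]$.
\end{theorem}

The function $s$ is increasing, with $s(K)\to3$ as $K\downarrow1$ and $s(K)\sim K/8$ as $K\to\infty$. Thus planar solutions are always $C^3$, and they are all $C^4$ exactly when $K>(13+4\sqrt{10})/3$.

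In high dimensions, the Evans--Krylov theorem admits no substantial improvement.

\begin{theorem}\label{thm:high}
For every $K>1$ there are $c>0$ and $n_0$ with the following property. For each $n\ge n_0$, equation \eqref{eq:pucci} has a nonzero solution $u\in C^2(\R^n)$ that is homogeneous of degree $2+\varepsilon$, where $0<\varepsilon\le e^{-cn}$. In particular, $u\notin C^{2,\beta}(B_1)$ for $\varepsilon<\beta\le1$.
\end{theorem}

We know of no earlier proof of $C^{2,1}$ regularity for \eqref{eq:pucci} in the plane, and of no earlier counterexample in any dimension.

\begin{remark}\label{rem:scope}
\begin{enumerate}[label=(\roman*)]
\item Solutions need not be $C^3$ when $n\ge3$; see Remark~\ref{rem:three}. We do not determine the smallest dimension in which $C^{2,1}$ regularity fails. That question remains open, in particular for $n=3$.
\item Convexity alone does not give $C^{2,1}$ regularity in the plane. Remark~\ref{rem:bellman} contains a counterexample for a Bellman equation with three operators.
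\item The constant in \eqref{eq:main} is obtained by compactness and is not explicit.
\end{enumerate}
\end{remark}

\subsection{Consequences}

Section~\ref{sec:consequences} contains three applications in the plane. At a point where $D^2u=0$, the solution differs from its tangent plane by at most $C\norm u_{L^\infty}\abs{x-x_0}^{s(K)}$ (Corollary~\ref{cor:flat}). An entire solution of growth $o(\abs x^{s(K)})$ is a polynomial of degree at most two, and this growth condition is sharp (Corollary~\ref{cor:liouville}). Finally, for every $0<\beta<1$,
\[
	\M(D^2u)\in C^{0,\beta}\quad\Longrightarrow\quad u\in C^{2,\beta}_{\mathrm{loc}}
\]
(Corollary~\ref{cor:schauder}). Caffarelli's Schauder theory \cite{Caffarelli} gives this implication for $\beta<\gamma_0$. By Theorem~\ref{thm:high}, it is false in high dimensions.

\subsection{Contribution and proof strategy}

The passage to uniform estimates uses the scheme of Manfredi, Sobral, Teixeira, and Urbano \cite{MSTU} for planar $p$-harmonic functions; see also \cite{STU}, where the underlying compactness method is credited to Sobral and Teixeira. In that scheme, each solution is known to decay at its critical points, with a constant that depends on the solution. Compactness converts this into an improvement at one of finitely many scales, which is iterated until the equation is no longer degenerate. Here the Hessian takes the place of the gradient, and the \emph{flat points}, where $D^2u=0$, take the place of the critical points.

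The scheme needs a qualitative input, which was not available for \eqref{eq:pucci}. We obtain it by showing that $u_{zz}$ is quasiregular and that its local inverse solves a linear system, which can be solved by Fourier series. This step adapts the hodograph method of Iwaniec and Manfredi \cite{IM}. For earlier computations of homogeneous planar solutions of \eqref{eq:pucci}, see \cite{Leoni}.

The argument of \cite{MSTU} loses the endpoint order. We recover it by treating the zeros of $u_{zz}$ according to their index. At a multiple zero the decay is strictly faster than required, so the iteration continues without loss. Near a simple zero, the Fourier expansion is stable under perturbation of the solution and controls all smaller scales at once, so the iteration can stop.

Section~\ref{sec:flat} studies flat points, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. After the applications in Section~\ref{sec:consequences}, we prove Theorem~\ref{thm:high} in Section~\ref{sec:examples} by a shooting argument.

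\section{Flat points and compactness}\label{sec:flat}

In Sections~\ref{sec:flat}--\ref{sec:consequences} we identify $\R^2$ with $\C$ and set
\[
	s=s(K),\qquad\alpha=s-2,\qquad\kappa=\frac{K-1}{K+1}.
\]
Constants depend only on $K$ unless stated otherwise. By the Evans--Krylov theorem \cite[Theorem~6.6]{CC}, solutions in $B_1$ satisfy
\begin{equation}\label{eq:EK}
	\norm u_{C^{2,\gamma_0}(B_{3/4})}\le C_0\norm u_{L^\infty(B_1)}.
\end{equation}

We call $h=u_{zz}$ the \emph{complex Hessian} of $u$. If $\lambda_1\ge\lambda_2$ are the eigenvalues of $D^2u$, then $4u_{z\bar z}=\lambda_1+\lambda_2$ and $4\abs h=\lambda_1-\lambda_2$. Equation \eqref{eq:pucci} is equivalent to $K\lambda_1+\lambda_2=0$, that is, to
\begin{equation}\label{eq:complex}
	u_{z\bar z}+\kappa\abs{u_{zz}}=0.
\end{equation}
Hence $h$ determines $D^2u$, and $\abs{D^2u}$ is a constant multiple of $\abs h$. Equation \eqref{eq:complex} is smooth where $h\ne0$, so $u$ is smooth there by Schauder theory.

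\begin{lemma}\label{lem:qr}
The complex Hessian of a solution belongs to $W^{1,2}_{\mathrm{loc}}$, is quasiregular, and satisfies
\begin{equation}\label{eq:h}
	h_{\bar z}+\kappa\,\partial_z\abs h=0\quad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ be a difference quotient of $u$, and put $g=w_z\in C^1$. By \eqref{eq:complex}, $\abs{g_{\bar z}}\le\kappa\abs{g_z}$. For $\eta\in C_c^\infty$, the identity $\int\abs{(\eta g)_z}^2=\int\abs{(\eta g)_{\bar z}}^2$ then gives
\[
	\int\eta^2\abs{Dg}^2\le C\int\abs g^2\abs{D\eta}^2.
\]
Since $u\in C^2$, the function $g$ is locally bounded independently of the increment. Thus $u\in W^{3,2}_{\mathrm{loc}}$, and \eqref{eq:h} follows by differentiating \eqref{eq:complex}. Finally, $\abs{\partial_z\abs h}\le\frac12(\abs{h_z}+\abs{h_{\bar z}})$ a.e., so $\abs{h_{\bar z}}\le\frac\kappa{2-\kappa}\abs{h_z}$.
\end{proof}

We use the following consequences of the Sto\"ilow factorization; see \cite[Chapters~3 and~5]{AIM}. A nonconstant quasiregular map $h$ on a domain is open and discrete. Near each point $z_0$, one has $h-h(z_0)=\chi^j$, where $\chi$ is a quasiconformal homeomorphism onto a disk centered at zero and $j\ge1$ is the \emph{index} of $z_0$. The topological degree of $h$ at a value is the sum of the indices of its preimages. The inverse of a quasiconformal map is quasiconformal, so it lies in $W^{1,2}_{\mathrm{loc}}$ and is differentiable a.e.

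For $\sigma>0$, define $\nu(\sigma)>0$ and $\epsilon(\sigma)\in(0,\kappa)$ by
\begin{equation}\label{eq:nu}
	\nu(\nu+1)=(1-\kappa^2)\,\sigma(\sigma+1),\qquad\epsilon=\frac{\kappa\sigma}{\nu+\sigma+1}.
\end{equation}
The function $\nu$ is strictly increasing, and $\nu(\sigma)\ge(1-\kappa^2)\sigma$. Since $1-\kappa^2=4K/(K+1)^2$, formula \eqref{eq:order} says exactly that $\nu(1)=1/\alpha$.

\begin{lemma}\label{lem:hodograph}
Let $h$ be the complex Hessian of a solution in a bounded domain $U$. Suppose that $h=\chi^j$, where $\chi$ is a quasiconformal homeomorphism from $U$ onto $\{\abs\zeta^j<t_0\}$. Put $z_0=\chi^{-1}(0)$ and $Z(t,\varphi)=\chi^{-1}(t^{1/j}e^{i\varphi/j})$. Then, for $0<t<t_0$,
\begin{equation}\label{eq:series}
	Z(t,\varphi)=z_0+\sum_{l\ge1}t^{\nu(l/j)}\Bigl(A_le^{il\varphi/j}+\epsilon(l/j)\,\overline{A_l}\,e^{-i(l+j)\varphi/j}\Bigr),
\end{equation}
with $A_1\ne0$. Moreover, for $0<t\le t_0/2$,
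\begin{equation}\label{eq:twosided}
	(1-\kappa)\abs{A_1}t^{\nu(1/j)}-Ct^{\nu(2/j)}\le\abs{Z(t,\varphi)-z_0}\le Ct^{\nu(1/j)},
\end{equation}
where $C$ depends only on $K$, $j$, $t_0$, and an upper bound for $\diam U$.
\end{lemma}

\begin{proof}
Let $\ell=\log t$, so that $h(Z)=e^{\ell+i\varphi}$. Away from $z_0$, regard $\ell$ and $\varphi$ locally as smooth functions of $z$. Then \eqref{eq:h} reads
\[
	e^{i\varphi}(\ell_{\bar z}+i\varphi_{\bar z})+\kappa\ell_z=0.
\]
Wherever $Z$ is differentiable, its differential is the inverse of that of $(\ell,\varphi)$. Hence $(\ell_z,\ell_{\bar z},\varphi_{\bar z})$ is a nonzero multiple of $(\overline{Z_\varphi},-Z_\varphi,Z_\ell)$, and
\begin{equation}\label{eq:linear}
	Z_\ell+iZ_\varphi=i\kappa e^{-i\varphi}\,\overline{Z_\varphi}\quad\text{a.e.}
\end{equation}

Expand $Z=\sum_{l\in\mathbb Z}c_l(\ell)e^{il\varphi/j}$. Since $Z\in W^{1,2}_{\mathrm{loc}}$, the coefficients are locally absolutely continuous. With $\sigma=l/j$ and $d_l=\overline{c_{-l-j}}$, equation \eqref{eq:linear} becomes
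\[
	\frac d{d\ell}\begin{pmatrix}c_l\\ d_l\end{pmatrix}
	=\begin{pmatrix}\sigma&-\kappa(\sigma+1)\\ \kappa\sigma&-(\sigma+1)\end{pmatrix}\begin{pmatrix}c_l\\ d_l\end{pmatrix}.
\]
The eigenvalues of this matrix are the two roots of the first equation in \eqref{eq:nu}. All coefficients remain bounded as $\ell\to-\infty$, and there are three cases.
\begin{itemize}
\item If $-j<l<0$, both eigenvalues are negative, so $c_l=0$.
\item If $l=0$, we obtain $d_0=0$, and $c_0$ is constant. Letting $t\to0$ gives $c_0=z_0$.
\item If $l\ge1$, one eigenvalue is negative. The other is $\nu(\sigma)$, with eigenvector $(1,\epsilon(\sigma))$. Thus $c_l=A_lt^{\nu(\sigma)}$ and $d_l=\epsilon(\sigma)c_l$.
\end{itemize}
This proves \eqref{eq:series}. For $l\ge1$ we have $\abs{c_l}\le\diam U$, so $\abs{A_l}\le t_0^{-\nu(l/j)}\diam U$. As $\nu$ grows at least linearly, the series converges absolutely. For $t\le t_0/2$, its tail from the index $l$ onward is $O(t^{\nu(l/j)})$, which gives \eqref{eq:twosided}.

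Let $l$ be the least index with $A_l\ne0$. Because $\epsilon<1$, the term $A_lt^{\nu(l/j)}e^{il\varphi/j}$ is larger in modulus than the sum of all the other terms of $Z-z_0$ when $t$ is small. Hence $Z(t,\cdot)$ winds $l$ times around $z_0$ as $\varphi$ runs over $[0,2\pi j]$. Since $\chi^{-1}$ is an orientation-preserving homeomorphism, $l=1$.
\end{proof}

At a zero of index $j$, the lemma gives $h(z)=O(\abs{z-z_0}^{1/\nu(1/j)})$. In particular,
\begin{equation}\label{eq:multiple}
	h(z)=o(\abs{z-z_0}^\alpha)\quad\text{at every zero of index }j\ge2.
\end{equation}

\subsection{Estimates at nonflat points}

Let $\Ncal$ be the set of complex Hessians $h$ of solutions in $B_1$ such that $\abs h\le1$ in $B_1$. If $h$ is the complex Hessian of $u$ and $r,M>0$, then $h(x+r\,\cdot)/M$ is the complex Hessian of the solution $u(x+r\,\cdot)/(Mr^2)$.

\begin{lemma}\label{lem:nonflat}
For every $\delta>0$ there are $\tau\in(0,1/4)$ and $C_\delta$ such that every solution with $h\in\Ncal$ and $\abs{h(0)}\ge\delta$ satisfies
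\[
	\abs{D^iu}\le C_\delta\quad\text{in }B_\tau,\qquad2\le i\le m+1.
\]
\end{lemma}

\begin{proof}
After subtracting an affine function, we may assume $\abs u\le C$. By \eqref{eq:EK}, $\delta/2\le\abs h\le1$ in $B_{2\tau}$ for some $\tau=\tau(K,\delta)$. On this range of Hessians, the operator in \eqref{eq:complex} is uniformly elliptic and has bounded derivatives of every order. The difference quotients of $u$ therefore solve linear equations whose coefficients are bounded in $C^{0,\gamma_0}$. Repeated use of the Schauder estimates \cite[Chapter~6]{GT} on shrinking balls gives the claim.
\end{proof}

\subsection{Growth near flat points}

Let $\Kcal$ be the closure in $C(\overline B_{1/2})$ of the restrictions of the elements of $\Ncal$. By \eqref{eq:EK}, $\Kcal$ is compact, and each of its elements is the complex Hessian of a solution in $B_{1/2}$. The next lemma is the source of the endpoint estimate.

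\begin{lemma}\label{lem:simple}
Suppose that $g\in\Kcal$ has a zero of index one at the origin. There are a neighborhood $O$ of $g$ in $\Kcal$ and a constant $C_g$ such that
\[
	\abs{h(z)}\le C_g\bigl(\abs{h(0)}+\abs z^\alpha\bigr)\qquad\text{for all }h\in O\text{ and }z\in B_{1/2}.
\]
\end{lemma}

\begin{proof}
Choose $r<1/2$ so that $g$ is injective on $\overline B_r$, and set $t_0=\frac12\min_{\partial B_r}\abs g$. If $h\in\Kcal$ and $\norm{h-g}_\infty<t_0$, then
\[
	\deg(h,B_r,w)=\deg(g,B_r,0)=1\qquad\text{for }\abs w<t_0.
\]
Each such $w$ therefore has exactly one preimage $Z_h(w)$ in $B_r$. So $h$ maps $B_r\cap\{\abs h<t_0\}$ quasiconformally onto the disk $\{\abs w<t_0\}$, and Lemma~\ref{lem:hodograph} applies with $j=1$.

As $h\to g$, every limit point $z$ of $Z_h(w)$ lies in $\overline B_r$ and satisfies $g(z)=w$. Hence $Z_h\to Z_g$ pointwise and boundedly, and the leading coefficient of $Z_h$ in \eqref{eq:series} tends to that of $Z_g$, which is nonzero. By \eqref{eq:twosided}, there are a neighborhood $O$ of $g$ and constants $t_1,c,C>0$, depending on $g$, such that
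\begin{equation}\label{eq:stable}
	c\abs w^{1/\alpha}\le\abs{Z_h(w)-Z_h(0)}\le C\abs w^{1/\alpha}\qquad\text{for }h\in O,\ \abs w\le t_1.
\end{equation}

Shrinking $O$, we find $r_1<r$ such that $\abs h\le t_1$ in $B_{r_1}$ for every $h\in O$. For $z\in B_{r_1}$ we have $Z_h(h(z))=z$. Applying \eqref{eq:stable} first with $w=h(z)$ and then with $w=h(0)$, we obtain
\[
	c\abs{h(z)}^{1/\alpha}\le\abs z+\abs{Z_h(0)}\le\abs z+C\abs{h(0)}^{1/\alpha}.
\]
For $\abs z\ge r_1$, it suffices to note that $\abs{h(z)}\le1\le r_1^{-\alpha}\abs z^\alpha$.
\end{proof}

\begin{lemma}\label{lem:scales}
There are a constant $C_1$ and radii $\rho_1,\dots,\rho_N\in(0,1/4)$ such that every $h\in\Ncal$ satisfies at least one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\abs h\le\rho_i^\alpha$ in $B_{\rho_i}$, for some $i\in\{1,\dots,N\}$;
\item $\abs{h(z)}\le C_1(\abs{h(0)}+\abs z^\alpha)$ for every $z\in B_1$.
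\end{enumerate}
\end{lemma}

\begin{proof}
We assign an open neighborhood $O_g\subset\Kcal$ to each $g\in\Kcal$.

If $g(0)\ne0$, let $O_g=\{h:\abs{h(0)}>\abs{g(0)}/2\}$. If the origin is a zero of index one, let $O_g$ be given by Lemma~\ref{lem:simple}. In both cases, since $\abs h\le1$, alternative (b) holds for all $h\in\Ncal$ whose restriction lies in $O_g$, with a constant depending only on $g$.

In the remaining case, either $g\equiv0$ or the origin is a zero of index at least two. By \eqref{eq:multiple}, there is $\rho_g\in(0,1/4)$ such that
\[
	O_g=\bigl\{h\in\Kcal:\norm h_{L^\infty(B_{\rho_g})}<\rho_g^\alpha\bigr\}
\]
contains $g$. On this set, (a) holds with the radius $\rho_g$.

Finitely many of the sets $O_g$ cover $\Kcal$. We take the corresponding radii and the largest of the corresponding constants.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first iterate Lemma~\ref{lem:scales}. Put $\theta=\min_i\rho_i$.

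\begin{proposition}\label{prop:growth}
Every $h\in\Ncal$ satisfies
\begin{equation}\label{eq:growth}
	\abs{h(z)}\le C\bigl(\abs{h(0)}+\abs z^\alpha\bigr)\qquad\text{for }z\in B_1.
\end{equation}
\end{proposition}

\begin{proof}
Start with $R_0=1$, and suppose that $h_l=R_l^{-\alpha}h(R_l\,\cdot)$ belongs to $\Ncal$. If $h_l$ satisfies (b), we stop. Otherwise it satisfies (a) with some radius $\rho_i$. We then set $R_{l+1}=\rho_iR_l$, so that $h_{l+1}\in\Ncal$.

Whenever $R_{l+1}$ is defined, we have $\theta R_l\le R_{l+1}\le R_l/4$, and therefore
\[
	\abs{h(z)}\le R_l^\alpha\le\theta^{-\alpha}\abs z^\alpha\qquad\text{for }R_{l+1}\le\abs z<R_l.
\]
If the process never stops, these annuli cover $B_1\setminus\{0\}$, and \eqref{eq:growth} follows. If it stops at step $L$, they cover $B_1\setminus B_{R_L}$. In that case, alternative (b) for $h_L$ says precisely that $\abs{h(z)}\le C_1(\abs{h(0)}+\abs z^\alpha)$ in $B_{R_L}$.
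\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The estimate.} By \eqref{eq:EK}, after dividing $u$ by a constant multiple of $\norm u_{L^\infty(B_1)}$, we may assume that $\norm u_{C^2(B_{3/4})}\le C$ and $\abs h\le1$ in $B_{3/4}$. We may also assume $h\not\equiv0$, so that the zeros of $h$ are isolated. For $x\in B_{1/2}$, Proposition~\ref{prop:growth} applied to $h(x+\cdot/4)$ gives
\begin{equation}\label{eq:growth2}
	\abs{h(y)}\le C\bigl(\abs{h(x)}+\abs{y-x}^\alpha\bigr)\qquad\text{for }y\in B_{1/4}(x).
\end{equation}

Set $\varrho(x)=\frac14\abs{h(x)}^{1/\alpha}$, and suppose that $\varrho(x)>0$. By \eqref{eq:growth2}, the function $h(x+\varrho(x)\,\cdot)/(C_2\abs{h(x)})$ belongs to $\Ncal$ for a suitable constant $C_2$. Its modulus at the origin is $1/C_2$. Lemma~\ref{lem:nonflat} yields
\begin{equation}\label{eq:derivatives}
	\abs{D^iu}\le C\varrho(x)^{s-i}\quad\text{in }B_{\tau\varrho(x)}(x),\qquad2\le i\le m+1.
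\end{equation}
For $2\le i\le m$ the exponent $s-i$ is positive. So $D^iu$ is bounded in $B_{1/2}$ and tends to zero at each flat point. Since the flat points are isolated, $u\in C^m(B_{1/2})$, and $\abs{D^mu}\le C\varrho^\gamma$ throughout $B_{1/2}$.

Now take $x,y\in B_{1/2}$ with $\varrho(y)\le\varrho(x)$. If $\abs{x-y}<\tau\varrho(x)$, then \eqref{eq:derivatives} with $i=m+1$ gives
\[
	\abs{D^mu(x)-D^mu(y)}\le C\varrho(x)^{\gamma-1}\abs{x-y}\le C\abs{x-y}^\gamma.
\]
Otherwise, $\abs{D^mu(x)}+\abs{D^mu(y)}\le C\varrho(x)^\gamma\le C\abs{x-y}^\gamma$. This proves \eqref{eq:main}.

\smallskip
\emph{Optimality.} Let $\epsilon=\epsilon(1)<1/2$. The function
\[
	Z(t,\varphi)=t^{1/\alpha}\bigl(e^{i\varphi}+\epsilon e^{-2i\varphi}\bigr)
\]
solves \eqref{eq:linear} and winds once around the origin as $\varphi$ runs over $[0,2\pi]$. Moreover,
\[
	\im(\overline ZZ_\varphi)=t^{2/\alpha}(1-2\epsilon^2-\epsilon\cos3\varphi)\ge t^{2/\alpha}(1-2\epsilon)(1+\epsilon)>0.
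\]
Thus $te^{i\varphi}\mapsto Z(t,\varphi)$ is a diffeomorphism of $\C\setminus\{0\}$. Its inverse $h$, extended by $h(0)=0$, is continuous, injective, and homogeneous of degree $\alpha$. Reversing the derivation of \eqref{eq:linear} shows that $h$ satisfies \eqref{eq:h} away from the origin.

The continuous form $h\,dz-\kappa\abs h\,d\bar z$ is therefore closed in $\C$, and it equals $dg$ for some $g\in C^1(\C)$ with $g(0)=0$. Since $g_{\bar z}$ is real, $g\,dz+\bar g\,d\bar z$ is closed as well. It equals $dU$ for a real function $U\in C^2(\C)$ with $U(0)=0$. Then $U_{zz}=h$ and $U_{z\bar z}=-\kappa\abs h$. So $U$ is a nonzero solution, homogeneous of degree $s$.

If $U$ had one of the additional regularity properties in the statement, Taylor's formula and homogeneity would force it to be a polynomial. Then $\abs h=-U_{z\bar z}/\kappa$ would be a nonzero, nonnegative homogeneous polynomial, and hence of even degree. The polynomial $h$ would then be even, which contradicts its injectivity.
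\end{proof}

\section{Consequences}\label{sec:consequences}

The first two applications follow directly from the growth estimate. The third also uses the theorem of \cite{CDS}.

\subsection{Decay at flat points}

\begin{corollary}\label{cor:flat}
Let $u$ be a bounded solution of \eqref{eq:pucci} in $B_1\subset\R^2$. If $x_0\in B_{1/2}$ and $D^2u(x_0)=0$, then
\[
	\abs{u(x)-u(x_0)-Du(x_0)\cdot(x-x_0)}\le C\norm u_{L^\infty(B_1)}\abs{x-x_0}^{s(K)}\qquad\text{in }B_{1/4}(x_0).
\]
\end{corollary}

\begin{proof}
By \eqref{eq:growth2}, $\abs{D^2u(x)}\le C\norm u_{L^\infty(B_1)}\abs{x-x_0}^\alpha$ in this ball. Integrate twice.
\end{proof}

\subsection{A Liouville theorem}

\begin{corollary}\label{cor:liouville}
If $u$ solves \eqref{eq:pucci} in $\R^2$ and $\sup_{B_R}\abs u=o(R^{s(K)})$ as $R\to\infty$, then $u$ is a polynomial of degree at most two. The conclusion fails if $o$ is replaced by $O$.
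\end{corollary}

\begin{proof}
We may assume $h\not\equiv0$. By \eqref{eq:EK}, $M_R=\sup_{B_R}\abs h$ is $o(R^\alpha)$. Proposition~\ref{prop:growth}, applied to $h(R\,\cdot)/M_R$, gives
\[
	\abs{h(z)}\le C\bigl(\abs{h(0)}+M_RR^{-\alpha}\abs z^\alpha\bigr)\qquad\text{in }B_R.
\]
Letting $R\to\infty$, we see that $h$ is bounded. The rescaled estimate \eqref{eq:EK} now gives $[D^2u]_{C^{0,\gamma_0}(B_{R/2})}\le CR^{-\gamma_0}$ for large $R$, so $D^2u$ is constant. The function $U$ from Section~\ref{sec:proof} proves the last assertion.
\end{proof}

\subsection{Schauder estimates}

Caffarelli, De Silva, and Savin \cite{CDS} proved that, if $L_1$ and $L_2$ are elliptic operators with constant coefficients and no lower-order terms, then planar solutions of $\max\{L_1v,L_2v\}=0$ are locally $C^{2,1}$. We combine this with Corollary~\ref{cor:flat} and the variable-scale version \cite{STU} of Caffarelli's iteration \cite{Caffarelli}.

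\begin{corollary}\label{cor:schauder}
Let $0<\beta<1$, and let $u$ be a bounded viscosity solution of $\M(D^2u)=f$ in $B_1\subset\R^2$, with $f\in C^{0,\beta}(B_1)$. Then
\[
	\norm u_{C^{2,\beta}(B_{1/2})}\le C(K,\beta)\bigl(\norm u_{L^\infty(B_1)}+\norm f_{C^{0,\beta}(B_1)}\bigr).
\]
\end{corollary}

\begin{proof}
For a symmetric matrix $A$, put $F_A(X)=\M(A+X)-\M(A)$. Let $\Fcal_\infty$ be the set of locally uniform limits of sequences $F_{A_i}$ with $\abs{A_i}\to\infty$, and let $\Fcal$ be the union of $\Fcal_\infty$ with the set of all $F_A$. Call a family of operators \emph{regular} if every solution $v$ near the origin of $G(D^2v)=0$, with $G$ in the family, satisfies $v-P=O(\abs x^{2+\beta'})$ for some quadratic polynomial $P$ and every $\beta'<1$.

\smallskip
\emph{Step 1: $\Fcal_\infty$ is regular.} If both eigenvalues of $A_i$ tend to infinity in modulus, the limit operator is linear. If one of them tends to $b\in\R$, the limit is, in suitable coordinates,
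\[
	aX_{11}+\mu(b+X_{22})-\mu(b),\qquad a\in\{1,K\}.
\]
In that case $w=v+\frac b2x_2^2-\frac{\mu(b)}{2a}x_1^2$ solves $\max\{aw_{11}+Kw_{22},\,aw_{11}+w_{22}\}=0$, so $v\in C^{2,1}_{\mathrm{loc}}$.

\smallskip
\emph{Step 2: iteration.} Let $\Gcal$ be $\Fcal_\infty$ or $\Fcal$, assume that it is regular, and fix any $\beta\in(0,1)$. We claim that there are $\delta,L>0$ with the following property. Suppose that
\begin{equation}\label{eq:small}
	F_A(D^2v)=f,\qquad\abs v\le1,\qquad\abs{f(x)}\le\delta\abs x^\beta\quad\text{in }B_1,
\end{equation}
and suppose also that $\abs A\ge L$ if $\Gcal=\Fcal_\infty$. Then there are $\rho\in[\delta,1/4]$ and a quadratic polynomial $P$, with coefficients bounded by $1/\delta$, such that
\[
	F_A(D^2P)=0,\qquad\abs{v-P}\le\rho^{2+\beta}\quad\text{in }B_\rho.
\]

If not, there are counterexamples $(v_i,A_i,f_i)$ with $\delta=1/i$ and $L=i$. By the Krylov--Safonov estimate and the stability of viscosity solutions \cite{CC}, a subsequence satisfies $F_{A_i}\to G\in\Gcal$ and $v_i\to v$ locally uniformly, with $G(D^2v)=0$. Regularity provides $P$ and $\rho\le1/4$ such that $G(D^2P)=0$ and $\abs{v-P}\le\frac12\rho^{2+\beta}$ in $B_\rho$. By ellipticity, there are $c_i\to0$ with $F_{A_i}(D^2P+2c_iI)=0$. For large $i$, the radius $\rho$ and the polynomial $P+c_i\abs x^2$ give a contradiction.

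The function $\rho^{-2-\beta}(v-P)(\rho\,\cdot)$ again satisfies \eqref{eq:small}, now with the matrix $A'=\rho^{-\beta}(A+D^2P)$. After enlarging $L$, the inequality $\abs A\ge L$ implies $\abs{A'}\ge L$. The claim can therefore be iterated, and the ratio of consecutive scales lies in $[\delta,1/4]$. Summing the rescaled polynomials, we obtain a quadratic polynomial $\overline P$, with coefficients bounded by $C(K,\beta)$, such that
\begin{equation}\label{eq:expansion}
	\abs{v-\overline P}\le C(K,\beta)\abs x^{2+\beta}\quad\text{in }B_1.
\end{equation}

\smallskip
\emph{Step 3: $\Fcal$ is regular.} It suffices to consider a solution $w$ of $\M(D^2w)=c$, with $c$ constant. It is $C^2$ by the Evans--Krylov theorem; let $T$ be its second-order Taylor polynomial at zero. If $D^2w(0)=0$, then $c=0$ and Corollary~\ref{cor:flat} applies. Otherwise, fix $\beta'<1$, take the corresponding $L$ from Step~2 for $\Fcal_\infty$, and set $\eta=\abs{D^2w(0)}/L$. For small $r$, the function $(w-T)(r\,\cdot)/(\eta r^2)$ satisfies \eqref{eq:small} with $f=0$ and $A=D^2w(0)/\eta$. So \eqref{eq:expansion} gives the required expansion.

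\smallskip
\emph{Step 4.} Fix $x_0\in B_{1/2}$, and choose $a\in\R$ with $\M(aI)=f(x_0)$. Let $M$ be a large constant multiple of $\norm u_{L^\infty}+\norm f_{C^{0,\beta}}$. Then
\[
	v(y)=M^{-1}\bigl(u(x_0+y/2)-a\abs y^2/8\bigr)
\]
satisfies \eqref{eq:small} with $A=aI/(4M)$ and right-hand side $(f(x_0+y/2)-f(x_0))/(4M)$. Step~2 for $\Fcal$ gives an expansion of order $2+\beta$ at $x_0$, with constants independent of $x_0$. The estimate follows from the characterization of $C^{2,\beta}$ by polynomial approximation.
\end{proof}

\section{Counterexamples}\label{sec:examples}

For $x,y\in\R^d$, both $\abs x^2-K\abs y^2$ and $\abs y^2-K\abs x^2$ solve \eqref{eq:pucci}. The solution in Theorem~\ref{thm:high} is modeled on their maximum, with a transition across the cone $\abs x=\abs y$. We look for it in the form $\abs x^{2+\varepsilon}\phi(\abs y/\abs x)$.

\begin{proof}[Proof of Theorem~\ref{thm:high}]
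Adding a dummy variable if necessary, we may assume that $n=2d$. Throughout, $d>K$ and $0\le\varepsilon\le1$.

\smallskip
\emph{Step 1: an ordinary differential equation.} For $\tau\ge0$ and $q\in\R$, define $w=w_\varepsilon(\tau,q)$ by
\begin{equation}\label{eq:w}
	\M(H)+(d-1)\bigl(\mu(q)-1\bigr)=0,\qquad
	H=(1+\varepsilon)\begin{pmatrix}q&0\\0&-1\end{pmatrix}+w\begin{pmatrix}\tau^2&-\tau\\-\tau&1\end{pmatrix}.
\end{equation}
The left-hand side equals $(d+\varepsilon)(\mu(q)-1)$ at $w=0$, and it increases in $w$ with slopes between $1+\tau^2$ and $K(1+\tau^2)$. So $w$ is well defined, is locally Lipschitz in $(\tau,q,\varepsilon)$, and vanishes at $q=1/K$. Moreover,
\begin{equation}\label{eq:wlower}
	w\ge\frac d{2K}\bigl(1-\mu(q)\bigr)\ge\frac d{2K}\Bigl(\frac1K-q\Bigr)\qquad\text{for }q\le\frac1K,\ \tau\le1.
\end{equation}
Consider the equation
\begin{equation}\label{eq:ode}
	\tau q'=w_\varepsilon(\tau,q)\,(q-\tau^2)-\varepsilon q,\qquad q(0)=q_0\coloneqq\frac d{K(d+\varepsilon)}.
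\end{equation}

Near $(\tau,q)=(0,q_0)$, the matrix $H$ has eigenvalues of opposite signs, and $w$ is a smooth function of $(\tau^2,q,\varepsilon)$. There we have $w_\varepsilon(0,q)=(d+\varepsilon)(1-Kq)$, so $w_\varepsilon(0,q_0)=\varepsilon$. In the time variable $\log\tau$, the pair $(\tau^2,q)$ therefore solves a smooth autonomous system with an equilibrium at $(0,q_0)$, whose eigenvalues are $2$ and $-d$. Its unstable manifold provides a solution $q$ of \eqref{eq:ode} which is a smooth function of $\tau^2$ near zero and depends continuously on $\varepsilon$. We continue this solution for increasing $\tau$.

If $\varepsilon=0$, then $q\equiv1/K$. If $\varepsilon>0$, then $q<1/K$ throughout, because $q_0<1/K$ and the right-hand side of \eqref{eq:ode} is negative at $q=1/K$. At $q=-1$ and $\tau\le1$, we have $\tau q'\le-d/K+1<0$ by \eqref{eq:wlower}. So the level $-1$ can only be crossed transversally.

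\smallskip
\emph{Step 2: shooting.} Fix $\tau_1\in(K^{-1/2},1)$, and put
\[
	\sigma=\tau_1^2-\frac1K,\qquad b=\frac{d\sigma}{2K}-1,\qquad c=\frac{\sigma(1-\tau_1)}{4K},\qquad\varepsilon_0=e^{-cd}.
\]
We claim that, if $d$ is large and $\varepsilon=\varepsilon_0$, then $q$ reaches $-1$ before $\tau=1$. Otherwise $p=1/K-q$ takes values in $(0,2)$ on $[\tau_1,1]$. By \eqref{eq:wlower}, on this interval,
\[
	\tau p'=w(\tau^2-q)+\varepsilon_0q\ge bp+\frac{\varepsilon_0}K.
\]
Since $b>0$ for large $d$ and $\tau\le1$, it follows that
\[
	p(1)\ge\frac{\varepsilon_0}{Kb}\bigl(e^{b(1-\tau_1)}-1\bigr).
\]
As $b(1-\tau_1)\ge2cd-1$, the right-hand side tends to infinity with $d$. This proves the claim.

Now consider two subsets of $[0,\varepsilon_0]$: the values of $\varepsilon$ for which $q>-1$ on $[0,1]$, and those for which $q$ reaches $-1$ before $\tau=1$. They are disjoint, and they are relatively open by continuous dependence and transversality. The first contains $0$ and the second contains $\varepsilon_0$. Hence some $\varepsilon\in(0,\varepsilon_0)$ lies in neither, and for this value $q(1)=-1$.

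\smallskip
\emph{Step 3: the solution.} With this $\varepsilon$, and writing $w=w_\varepsilon(\tau,q(\tau))$, define
\[
	B(\tau)=\exp\int_0^\tau\frac{\varepsilon-w(t)}t\,dt,\qquad\phi(\tau)=\frac{(q-\tau^2)B}{2+\varepsilon}.
\]
Near zero, both are smooth functions of $\tau^2$. From \eqref{eq:ode} we obtain $(qB)'=-\tau wB$ and $\phi'=-\tau B$. In particular, $\phi\in C^2([0,1])$.

Write $r=\abs x$ and $t=\abs y$, and set $u=r^{2+\varepsilon}\phi(t/r)$ for $t\le r$. At $r=1$ and $t=\tau$, differentiation gives
\[
	\frac{u_r}r=qB,\qquad\frac{u_t}t=-B,\qquad\begin{pmatrix}u_{rr}&u_{rt}\\u_{rt}&u_{tt}\end{pmatrix}=BH.
\]
The eigenvalues of $D^2u$ are those of $BH$, together with $u_r/r$ and $u_t/t$, each repeated $d-1$ times. So \eqref{eq:w} and homogeneity show that $\M(D^2u)=0$ in $\{t\le r\}\setminus\{0\}$.

Since $q(1)=-1$, we have $u_r=u_t$ on $\{r=t\}$. The extension $u(x,y)=u(y,x)$ is therefore $C^2$ away from the origin. It is also $C^2$ at the origin, because it is homogeneous of degree greater than two. Finally,
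\[
	u(x,0)=\frac{q_0}{2+\varepsilon}\abs x^{2+\varepsilon},
\]
so $u\notin C^{2,\beta}(B_1)$ for $\beta>\varepsilon$. The theorem follows after decreasing $c$.
\end{proof}

\begin{remark}\label{rem:three}
For every $K>1$ and $n\ge3$, some solution of \eqref{eq:pucci} is not $C^3$. Let $g$ solve $Kg'+\mu(g/r)=K$ near $r=1$, with $g(1)=0$. With $r=(x_1^2+x_2^2)^{1/2}$, set
\[
	u=\int_1^rg(t)\,dt-\frac K2x_3^2.
\]
The eigenvalues of $D^2u$ are $g'>0$, $g/r$, $-K$, and possibly zeros. So $u$ is a solution near $\{r=1\}$. However, $g''(1^+)=-1$ and $g''(1^-)=-1/K$.
\end{remark}

\begin{remark}\label{rem:bellman}
Let $L_0=3\partial_{11}+\partial_{22}$, and let $L_1,L_2$ be its rotations by $\pm2\pi/3$. The equation $\max_iL_iu=0$ has a planar solution that is not $C^{2,1}$. In the sector $\abs{\arg z}\le\pi/3$, put
\[
	u=\re\zeta^\sigma,\qquad\zeta=x_1+i\sqrt3\,x_2,\qquad\sigma=1+\frac{3\pi}{4\arctan3}\approx2.886.
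\]
Then $L_0u=0$. On the sides of the sector, $\arg\zeta=\pm\arctan3$, and the choice of $\sigma$ makes the normal derivative of $u$ vanish. Extension by rotation thus gives a function in $C^2(\R^2)$, homogeneous of degree $\sigma<3$.

It remains to check that $L_0u=\max_iL_iu$ in the sector. Since
\[
	L_ju=8u_{z\bar z}+4\re\bigl(e^{4\pi ij/3}u_{zz}\bigr)
\]
for a suitable numbering, this amounts to $\abs{\arg u_{zz}}\le\pi/3$. In the sector,
\[
	u_{zz}=\sigma(\sigma-1)\Bigl(\re\zeta^{\sigma-2}+i\tfrac{\sqrt3}2\im\zeta^{\sigma-2}\Bigr),\qquad
	\abs{\arg\zeta^{\sigma-2}}\le\tfrac{3\pi}4-\arctan3=\arctan2,
\]
which gives the required inequality. Thus the $C^{2,1}$ theorem of \cite{CDS} does not extend from two operators to three.
\end{remark}

\end{document}
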